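\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Dt}{D_{\mathrm{tor}}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
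\newtheorem{lem}[theorem]{Lemma}
\newtheorem{step}{Step}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{nota}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{theorem}

\title[Ample normal bundles in positive characteristic]{Hartshorne's conjecture on ample normal bundles in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a smooth projective variety in characteristic $p>0$, and let $X$ and $Y$ be smooth subvarieties with $\dim X+\dim Y\geq \dim Z$.
We prove that $X$ meets $Y$ if the normal bundle of $X$ is ample and that of $Y$ is nef.
This settles Hartshorne's intersection conjecture in every positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
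\tableofcontents

\section{Introduction}

Ampleness of the normal bundle is one of the basic ways to express that a subvariety of higher codimension is positively embedded.
The condition involves only the first infinitesimal neighbourhood of the subvariety, yet it is expected to have global consequences.
For instance, two curves of positive self-intersection on a smooth projective surface always meet, by the Hodge index theorem.
In 1970, Hartshorne conjectured that any two smooth subvarieties with ample normal bundles meet, provided that their dimensions add up to at least that of the ambient variety \cite[Chapter III, Conjecture 4.5]{Har70}.

L\"ubke proved the conjecture for homogeneous complex manifolds \cite{Lub80}.
Fulton and Lazarsfeld showed that it holds if a multiple of one of the subvarieties moves in a covering family, and also that there need not be such a multiple \cite{FL82}.
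Under curvature assumptions on the normal bundles, it was proved for hypersurfaces in homogeneous manifolds \cite{Bar87}, \cite{BDM94}, for $\P^2$-bundles over surfaces \cite{BPS90}, and for several other classes of complex manifolds \cite{Pet08}.
Ottem established related positivity statements for curves \cite{Ott16}.
Most of this work relies on complex analysis or on vanishing theorems in characteristic zero.
The purpose of this paper is to prove the conjecture in positive characteristic.

\begin{theoremA}[Theorem \ref{t main}]\label{intro main}
Let $Z$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$.
Let $X$ and $Y$ be smooth closed subvarieties of $Z$ with ample normal bundles.
If $\dim X+\dim Y\geq\dim Z$, then $X\cap Y\neq\emptyset$.
\end{theoremA}

\begin{rem}
\begin{enumerate}
\item There is no restriction on $p$ or on the dimensions, and none of $X$, $Y$, $Z$ is assumed to lift to characteristic zero.
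\item By reduction modulo $p$, Theorem \ref{intro main} implies the conjecture over every algebraically closed field (Theorem \ref{t all char}).
\item In characteristic zero, the main cohomological consequence of ampleness of $N_X$ is Hartshorne's theorem that, in degrees less than $\dim X$, the cohomology of vector bundles on the formal completion along $X$ is finite-dimensional \cite[\S 5]{Har68}.
This statement is false in every positive characteristic (Example \ref{e infinite}).
\end{enumerate}
\end{rem}

Two fibres of a fibration show that nefness of both normal bundles is not enough.
Our argument does, however, allow one of them to be nef, and it applies to local complete intersections.

\begin{theoremA}[Theorem \ref{t main}]\label{intro nef}
Let $Z$ be as in Theorem \ref{intro main}, and let $X$ and $Y$ be local complete intersection subvarieties of $Z$ with $\dim X+\dim Y\geq\dim Z$.
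If $N_X$ is ample and $N_Y$ is nef, then $X\cap Y\neq\emptyset$.
\end{theoremA}

One consequence is a Lefschetz theorem for fundamental groups.

\begin{theoremA}[Theorem \ref{t pi1}]
Let $Z$ be as in Theorem \ref{intro main}, and let $X\subset Z$ be a smooth closed subvariety with ample normal bundle such that $2\dim X\geq\dim Z$.
Then the homomorphism of \'etale fundamental groups $\pi_1(X)\to\pi_1(Z)$ is surjective.
\end{theoremA}

\subsection{Overview of the proof of Theorem \ref{intro nef}}

Set $n:=\dim Z$ and $m:=n-\dim Y$, and suppose that $X\cap Y=\emptyset$.
We look for sheaves of algebras $\cD_X$ and $\cD_Y$, supported on $X$ and $Y$, which have two competing properties.
They should have little cohomology below the top degree, and they should be thick enough to detect almost all sections of a high power of an ample line bundle.
The argument has three parts.

(1) \emph{Divided powers.}
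The ordinary infinitesimal neighbourhoods of $X$ are built from the bundles $\Sym^j(N_X^\vee)$.
In characteristic $p$, their duals are the divided powers of $N_X$, for which Serre vanishing fails.
We use divided power envelopes instead.
These are built from the divided powers of $N_X^\vee$, whose duals are the symmetric powers of $N_X$.
This gives the first property.

(2) \emph{Thickenings over the Witt vectors.}
In characteristic $p$, a divided power envelope does not have the second property, since $f^p=p!\,f^{[p]}=0$ for every equation $f$ of $X$.
Over the Witt ring $W$, the relation $f^j=j!\,f^{[j]}$ loses only a controlled power of $p$.
As $Z$ need not lift to $W$, we embed it in a projective space over $W$ and work on the subscheme $Z_a$ defined by the $a$-th power of its ideal.
For fixed $s$, the proportion of $\MO_{Z_a}$ killed by $p^s$ tends to zero as $a\to\infty$.
Pulling back $X$ and $Y$ by a high power of Frobenius gives subschemes of $Z_a$, and we take $\cD_X$ and $\cD_Y$ to be their divided power envelopes.
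Then the maps
\[
\omega_{Z_a}\to\omega_{Z_a}\otimes\cD_X\qquad\text{and}\qquad\MO_{Z_a}\to\cD_Y
\]
are almost injective on sections in a long range of degrees (Proposition \ref{p faithful}).

(3) \emph{A length inequality.}
We push everything forward to $\P^n_W$ and truncate $\omega_{Z_a}\otimes\cD_X$ in degrees less than $m$, using a $t$-structure given by Beilinson's tilting bundle.
The result is a coherent complex of controlled size.
Disjointness of $X$ and $Y$ forces the map from its dual to $\cD_Y$ to vanish.
Since a map and its dual have the same generic rank, the two maps in (2) cannot both be almost injective (Proposition \ref{p key}).
This is the desired contradiction.

\section{Preliminaries}

\subsection{Notation}

The following conventions are in force throughout.
\begin{enumerate}
\item Except in Theorem \ref{t all char}, $k$ is an algebraically closed field of characteristic $p>0$.
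We write $W$ for its ring of Witt vectors, $K$ for the fraction field of $W$, and $\len M$ for the length of a $W$-module $M$.
\item Varieties are integral and subvarieties are closed.
If $V$ is a local complete intersection (\emph{lci}) subvariety of a smooth variety $Z$, with ideal $I_V$, then $N_V:=(I_V/I_V^2)^\vee$.
\item A vector bundle $N$ is \emph{ample} (resp.\ \emph{nef}) if so is $\MO(1)$ on $\P(N):=\Proj\Sym N$.
We write $\Gamma^j(N):=(\Sym^j(N^\vee))^\vee$ for the $j$-th divided power.
\item The letter $q$ always denotes a power of $p$, and $F_q$ denotes the absolute $q$-th power Frobenius morphism.
\item Regularity of a coherent sheaf is meant in the sense of Castelnuovo and Mumford.
\end{enumerate}

\subsection{Uniform vanishing for symmetric powers}

Here $Z\subset\P^{n+c}_k$ is a smooth projective variety of dimension $n$, and $V\subset Z$ is an lci subvariety with $V\neq Z$.
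Set $\cS_j:=\Sym^jN_V\otimes\det N_V$.

\begin{lem}\label{l regular}
\begin{enumerate}
\item Assume that $N_V$ is ample.
For every $\rho\in\Z$, there is a constant $C$ such that
\[
\sum_{j\geq0}\sum_{i>0}h^i(V,\cS_j\otimes\cB|_V)\leq C\,h^0(Z,\cB(\rho))
\]
for all $\rho$-regular vector bundles $\cB$ on $Z$.
\item Assume that $N_V$ is nef.
There is $\rho\in\Z$ such that $H^i(V,\cS_j\otimes\cB|_V)=0$ for all $i>0$, all $j\geq0$, and all $\rho$-regular vector bundles $\cB$ on $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
We resolve $\cB$ as in \cite[\S 3]{Ara04}.
Fix $R\geq1$ such that $\MO_Z$ is $R$-regular.
If $\cB$ is $\rho$-regular, then $H^0(\cB(\rho))\otimes\MO_Z(-\rho)\to\cB$ is surjective, and it is surjective on global sections after twisting by $\MO_Z(\rho+R-1)$.
The long exact sequence then shows that its kernel is $(\rho+R)$-regular.
Iterating, we obtain a resolution
\[
\cdots\to\MO_Z(-\rho-R)^{\oplus b_1}\to\MO_Z(-\rho)^{\oplus b_0}\to\cB\to0,
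\]
where $b_l\leq h^0(\MO_Z(R))^l\,h^0(\cB(\rho))$.
It is locally split, so it stays exact on $V$.
Therefore
\begin{equation}\label{e resolution}
h^i(V,\cS_j\otimes\cB|_V)\leq\sum_{l=0}^nb_l\,h^{i+l}(V,\cS_j(-\rho-lR)).
\end{equation}
If $N_V$ is ample, then Serre vanishing on $\P(N_V)$ shows that the sheaves $\cS_j(-\rho-lR)$, $0\leq l\leq n$, have no higher cohomology for $j\gg0$.
This gives (1).

If $N_V$ is nef, then $N_V(1)$ is ample.
By Fujita's vanishing theorem on $\P(N_V)$ (\cite{Fuj83}, \cite[Theorem 1.5]{Kee03}), there is $t_0$ such that $\cS_j(t)$ has no higher cohomology for $j,t\geq t_0$.
Applying Serre vanishing to the finitely many $j<t_0$, we find $t_1$ such that the same holds for all $j\geq0$ and $t\geq t_1$.
By \eqref{e resolution}, (2) holds with $\rho:=-t_1-nR$.
\end{proof}

We regard $\Gamma^j(N_V^\vee)$ as a coherent sheaf on $Z$ and set
\[
\cH_{q,j}:=F_q^*\bigl(\Gamma^j(N_V^\vee)\bigr),
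\]
where $F_q$ is the Frobenius morphism of $Z$.
This is a vector bundle on the subscheme defined by the Frobenius power $I_V^{[q]}$.

\begin{prop}\label{p Frobenius}
\begin{enumerate}
\item Assume that $N_V$ is ample, and fix an integer $b\geq1$.
There is a constant $C$ such that, for every vector bundle $\cG$ on $Z$, all $q\gg0$, and $0\leq l\leq b$, we have
\[
\sum_{j\geq0}\ \sum_{i<\dim V}h^i(Z,\cH_{q,j}\otimes\cG(lq))\leq C\rk(\cG)\,q^n.
\]
\item Assume that $N_V$ is nef.
There is an integer $d\geq1$ such that, for every vector bundle $\cG$ on $Z$ and all $q\gg0$, we have
\[
H^i(Z,\cH_{q,j}\otimes\cG(-lq))=0\qquad(i<\dim V,\ j\geq0,\ l\geq d).
\]
\end{enumerate}
The lower bound for $q$ may depend on $\cG$, but $C$ and $d$ do not.
\end{prop}

\begin{proof}
Consider the vector bundle $\cB:=F_{q*}(\cG^\vee\otimes\omega_Z)\simeq(F_{q*}\cG)^\vee\otimes\omega_Z$.
We have $h^i(Z,\cB(t))=h^i(Z,\cG^\vee\otimes\omega_Z(tq))$.
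Hence, for $q\gg0$, the bundle $\cB$ is $(n+1)$-regular and
\[
h^0(Z,\cB(n+1))\leq2(n+1)^n\deg(Z)\rk(\cG)\,q^n.
\]
The projection formula and Serre duality on $V$, whose dualising sheaf is $\omega_Z\otimes\det N_V$, give
\begin{align*}
h^i(Z,\cH_{q,j}\otimes\cG(lq))
&=h^i\bigl(V,\Gamma^j(N_V^\vee)\otimes(F_{q*}\cG)(l)|_V\bigr)\\
&=h^{\dim V-i}\bigl(V,\cS_j\otimes\cB(-l)|_V\bigr)
\end{align*}
for every $l\in\Z$.
The bundle $\cB(-l)$ is $(n+1+l)$-regular.
So (1) follows from Lemma \ref{l regular}(1), applied with $\rho=n+1+l$ for $0\leq l\leq b$.
For (2), take $\rho$ as in Lemma \ref{l regular}(2) and any $d\geq\max\{1,n+1-\rho\}$.
\end{proof}

\section{Torsion complexes on projective space}\label{s torsion}

In this section, $n\geq1$, $P:=\P^n_W$, and $P_k$ is the special fibre of $P$.
The letter $C$ denotes positive constants which depend only on $n$ and may change from line to line.

\subsection{Duality and Beilinson's equivalence}

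\begin{nota}\label{n derived}
Let $\Dqc$ be the derived category of complexes on $P$ with quasi-coherent cohomology.
Let $\Dt\subset\Dqc$ be the full subcategory of complexes whose cohomology is bounded, coherent, and killed by a power of $p$.
We write $H^i(B)$ for hypercohomology and $\cH^i(B)$ for cohomology sheaves.
For an object $B$ and a morphism $f\colon A\to B$ of $\Dqc$, set
\begin{align*}
\|B\|&:=\sum_{i\in\Z}\sum_{l=1}^{n+1}\len H^i(B(l)),\\
r_t(f)&:=\len\im\bigl(H^0(A(t))\to H^0(B(t))\bigr).
\end{align*}
Since $P$ is regular, the functor
\[
\DD(B):=R\mathcal{H}om(B,\MO_P(-n-1))[1]
\]
is an anti-equivalence of $\Dt$ with $\DD^2\simeq\mathrm{id}$.
For $B\in\Dt$, Grothendieck duality for $P$ over $W$ gives
\begin{equation}\label{e duality}
H^i((\DD B)(l))\simeq\Hom_W\bigl(H^{n-i}(B(-l)),K/W\bigr).
\end{equation}
\end{nota}

Let $T_+:=\bigoplus_{l=1}^{n+1}\MO_P(-l)$ and $T_-:=\bigoplus_{l=1}^{n+1}\MO_P(l)$, and set $E_\pm:=\End(T_\pm)$.
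These are finite free $W$-algebras.
Beilinson's theorem states that
\[
\Phi_\pm:=R\Hom(T_\pm,-)
\]
is an equivalence from $\Dqc$ to the derived category of right $E_\pm$-modules.
See \cite{Bei78}, and \cite[Derived Categories of Schemes, ``An example equivalence'']{Sta} for this form over an arbitrary ring.
Note that
\[
H^i(\Phi_\pm B)=\bigoplus_{l=1}^{n+1}H^i(B(\pm l)).
\]

\begin{lem}\label{l devissage}
Let $B\in\Dqc$.
\begin{enumerate}
\item If the total cohomology of $\Phi_+B$ or of $\Phi_-B$ has finite length, then $B\in\Dt$.
\item If $B\in\Dt$, then each of $B$ and $\DD B$ is an iterated extension of at most $C\|B\|$ objects of the form $\MO_{P_k}(-l)[i]$, where $0\leq l\leq n+1$ and $i\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $E_\pm$ has finitely many simple modules, and they are killed by $p$.
The triangular algebra $E_\pm/p$ has finite global dimension, and its indecomposable projective modules are $\Phi_\pm(\MO_{P_k}(\mp l))$ for $1\leq l\leq n+1$.
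Hence each simple module corresponds to an iterated extension of at most $C$ shifts of the sheaves $\MO_{P_k}(\mp l)$.
A complex of modules whose total cohomology has length $h$ is an iterated extension of at most $h$ shifts of simple modules.
This proves (1), and (2) for $B$.
For $\DD B$, use $\DD(\MO_{P_k}(-l))\simeq\MO_{P_k}(l-n-1)$.
\end{proof}

\subsection{A length inequality}

The next lemma approximates the generic rank of a morphism by its rank on sections, with an error which is linear in the size of the complexes.
It is analogous to the computation of ranks over amenable group algebras by F\o lner sets (cf.\ \cite{Ele03}).

\begin{lem}\label{l rank}
Let $f\colon A\to B$ be a morphism in $\Dt$, and let $t\geq n+1$.
Then
\[
|r_t(f)-r_t(\DD f)|\leq C(\|A\|+\|B\|)\,t^{n-1}.
\]
\end{lem}

\begin{proof}
Let $\eta$ be the generic point of $P_k$.
Let $r(f)$ be the length of the image of $\cH^0(f)_\eta$ over the discrete valuation ring $\MO_{P,\eta}$.
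At $\eta$, the functor $\DD$ is Matlis duality, so $r(f)=r(\DD f)$.
We shall prove
\begin{equation}\label{e generic rank}
\Bigl|r_t(f)-\tbinom{t+n}{n}r(f)\Bigr|\leq C(\|A\|+\|B\|)\,t^{n-1}.
\end{equation}
The sizes of $A$ and $B$ enter only through Lemma \ref{l devissage}(2).
Thus the same bound holds with $\DD f$ in place of $f$ on the left, and the lemma follows.

Consider the sheaves $\cH^i(A)$ and $\cH^i(B)$, together with the kernel, image, and cokernel of $\cH^0(f)$.
Choose a closed point $x\in P_k$ near which the graded pieces of their $p$-adic filtrations are free over $\MO_{P_k}$.
Let $\mathfrak m\subset\MO_P$ be the ideal of a $W$-point through $x$, and set $\cQ:=\MO_P/\mathfrak m^{t+1}$.
Then $\cQ$ is free over $W$ of rank $\binom{t+n}{n}$.
It is therefore Tor-independent of $\MO_{P_k}$, and hence of all the sheaves just listed.
It follows that the image of
\[
H^0(A\otimes^L\cQ(t))\to H^0(B\otimes^L\cQ(t))
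\]
has length $\binom{t+n}{n}r(f)$.

For $0\leq l\leq n+1$, we have $\MO_{P_k}(-l)\otimes^L\mathfrak m^{t+1}(t)\simeq\mathfrak m_x^{t+1}(t-l)$, where $\mathfrak m_x\subset\MO_{P_k}$ is the ideal of $x$.
This sheaf has cohomology only in degree one, of dimension
\[
\tbinom{t+n}{n}-\tbinom{t-l+n}{n}\leq Ct^{n-1}.
\]
By Lemma \ref{l devissage}(2), the kernel and cokernel of $H^0(A(t))\to H^0(A\otimes^L\cQ(t))$ have length at most $C\|A\|t^{n-1}$.
The corresponding statement holds for $B$.
This proves \eqref{e generic rank}.
\end{proof}

\begin{prop}\label{p key}
Let $1\leq m\leq n$.
Let $A,A'\in\Dt$, let $\cE$ and $\cF$ be quasi-coherent sheaves on $P$ killed by a power of $p$, and let
\[
A\xrightarrow{\ \alpha\ }A'\xrightarrow{\ \beta\ }\cF,
\qquad
\DD A\xrightarrow{\ \gamma\ }\cE
\]
be morphisms in $\Dqc$.
Assume the following.
\begin{enumerate}
\item[(a)] $H^i((\DD A)(l))=0$ for $i>0$ and $1\leq l\leq n+1$.
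\item[(b)] $H^i(\cF(-l))=0$ for $i\neq n-m$ and $1\leq l\leq n+1$.
\item[(c)] $h:=\sum_{i<m}\sum_{l=1}^{n+1}\len H^i(\cE(l))$ is finite.
\item[(d)] $\gamma\circ\DD\alpha=0$.
\end{enumerate}
Then, for every $t\geq n+1$,
\[
r_t(\gamma)+r_t(\beta\circ\alpha)\leq\len H^0(A(t))+C(\|\DD A\|+h)\,t^{n-1}.
\]
\end{prop}

\begin{proof}
Let $(D^{\leq0},D^{\geq0})$ be the $t$-structure on $\Dqc$ which corresponds under $\Phi_+$ to the standard one, and let $\tau$ denote its truncation functors.
Thus $B\in D^{\leq j}$ if and only if $H^i(B(l))=0$ for $i>j$ and $1\leq l\leq n+1$.

\setcounter{step}{0}

\begin{step}\label{s1 key}
The morphism $\gamma$ factors as $\DD A\xrightarrow{f}B\to\cE$, where $B:=\tau_{\leq m-1}\cE$.
Moreover, $B\in\Dt$ and $\|B\|=h$.
\end{step}

\begin{proof}[Proof of Step \ref{s1 key}]
By (a), we have $\DD A\in D^{\leq0}\subset D^{\leq m-1}$, which gives the factorisation.
The rest follows from (c) and Lemma \ref{l devissage}(1).
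\end{proof}

\begin{step}\label{s2 key}
The morphism $\beta$ factors as $A'\xrightarrow{g}G\to\cF$, where $G\in\Dt$ and $\DD G\in D^{\leq m}$.
\end{step}

\begin{proof}[Proof of Step \ref{s2 key}]
By (b), we have $\Phi_-\cF\simeq M[m-n]$ for an $E_-$-module $M$ killed by a power of $p$.
This module is the filtered union of its submodules of finite length.
The complex $\Phi_-A'$ has a bounded above resolution by finitely generated projective modules.
Hence $\Phi_-\beta$ factors through $M'[m-n]$ for some submodule $M'\subset M$ of finite length.
Define $G$ by $\Phi_-G\simeq M'[m-n]$.
Then $G\in\Dt$ by Lemma \ref{l devissage}(1).
By \eqref{e duality}, we get $H^i((\DD G)(l))=0$ for $i\neq m$ and $1\leq l\leq n+1$.
\end{proof}

\begin{step}\label{s3 key}
The composition $\DD B\xrightarrow{\DD f}A\xrightarrow{\beta\circ\alpha}\cF$ is zero.
\end{step}

\begin{proof}[Proof of Step \ref{s3 key}]
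Set $\varphi:=f\circ\DD\alpha\circ\DD g\colon\DD G\to B$.
By (d), its composition with $B\to\cE$ is zero.
So $\varphi$ factors through $(\tau_{\geq m}\cE)[-1]$, which lies in $D^{\geq m+1}$.
As $\DD G\in D^{\leq m}$, we get $\varphi=0$.
Applying $\DD$ yields $g\circ\alpha\circ\DD f=0$, and $\beta$ factors through $g$.
\end{proof}

Step \ref{s1 key} gives $r_t(\gamma)\leq r_t(f)$, and Step \ref{s3 key} gives
\[
r_t(\DD f)+r_t(\beta\circ\alpha)\leq\len H^0(A(t)).
\]
The proposition now follows from Lemma \ref{l rank}, applied to $f$.
\end{proof}

\section{Divided power envelopes}

\subsection{Thickenings over the Witt vectors}

\begin{nota}\label{n thickening}
Let $Z\subset\P^{n+c}_k$ be a smooth projective variety of dimension $n\geq 1$ and degree $\delta$.
Let $J$ be the ideal of $Z$ in $\P^{n+c}_W$.
It contains $p$, and $J/J^2$ is a vector bundle of rank $c+1$ on $Z$.
For $a\geq1$, let $Z_a\subset\P^{n+c}_W$ be the subscheme defined by $J^a$, and set
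\[
\omega_{Z_a}:=\mathcal{E}xt^{c+1}_{\P^{n+c}_W}\bigl(\MO_{Z_a},\MO(-n-c-1)\bigr).
\]
The scheme $Z_a$ is Cohen--Macaulay, and $\omega_{Z_a}[n-1]$ is its relative dualising complex over $W$.

In this section, $\cM$ denotes either $\MO_{Z_a}$ or $\omega_{Z_a}$.
The powers of $J$ induce a finite filtration of $\cM$, which we call the \emph{standard filtration}.
Its graded pieces are the vector bundles $\Sym^i(J/J^2)$, respectively $\omega_Z\otimes(\Sym^i(J/J^2))^\vee$, for $0\leq i<a$.
Their ranks add up to
\[
\lambda_a:=\tbinom{a+c}{c+1}.
\]
At the generic point of $Z$, the kernel $\cM[p]$ and the cokernel $\cM/p\cM$ of multiplication by $p$ both have length
\begin{equation}\label{e mu}
\mu_a:=\tbinom{a+c-1}{c}=\frac{c+1}{a+c}\,\lambda_a.
\end{equation}
Indeed, the kernel and the cokernel have the same length there.
The length of $\MO_{Z_a}/p$ is the number of monomials of degree less than $a$ in $c$ variables, and $\omega_{Z_a}[p]$ is Matlis dual to $\MO_{Z_a}/p$ at this point.
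\end{nota}

\begin{nota}\label{n envelope}
In the setting of Notation \ref{n thickening}, let $V\subset Z$ be an lci subvariety of codimension $r\geq1$, and let $q\geq pa$.
Let $\mathfrak a\subset\MO_{Z_a}$ be the ideal generated by $p$ and by the $(q/p)$-th powers of the local functions vanishing on $V$.
We write $\cD_V$ for the divided power envelope of $\mathfrak a$ in $\MO_{Z_a}$, compatible with the usual divided powers on $p\Z_p$ \cite[\S 3]{BO78}.
It is a quasi-coherent $\MO_{Z_a}$-algebra which vanishes outside $V$.
Its dependence on $a$ and $q$ is left implicit.

Let $U\subset Z_a$ be an affine open subset, with coordinate ring $R$, and suppose that the images of $y_1,\dots,y_r\in R$ generate $I_V\subset\MO_Z$ on $U$.
Set $f_i:=y_i^{q/p}$.
The $(q/p)$-th power map is additive modulo $p$, and it kills $JR$ because $q/p\geq a$.
Hence $\mathfrak a|_U=(p,f_1,\dots,f_r)$.
We write $R\langle\xi\rangle$ for the divided power polynomial algebra in $\xi_1,\dots,\xi_r$.
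It is $R$-free on the divided monomials $\xi^{[\nu]}$, $\nu\in\Z_{\geq0}^r$.
\end{nota}

\subsection{Cohomology of the envelopes}

Part (3) of the next lemma is the conjugate filtration of a divided power envelope (cf.\ \cite[\S 3]{Bha12}).
We give the details because $Z_a$ is not flat over any quotient of $W$ in general.

\begin{lem}\label{l envelope}
With Notation \ref{n envelope}, the following statements hold.
\begin{enumerate}
\item $\cD_V(U)\simeq R\langle\xi\rangle/(\xi_1-f_1,\dots,\xi_r-f_r)$.
\item $\cM\otimes\cD_V$ has a finite filtration with graded pieces $\cG\otimes\cD_V$, where $\cG$ runs through the graded pieces of the standard filtration of $\cM$.
\item $\MO_Z\otimes\cD_V$ has an exhaustive increasing filtration, indexed by $j\geq0$, with graded pieces $\cH_{q,j}$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $S:=\MO_Z(U)$.
The sequences $f_1,\dots,f_r$ and $f_1^p,\dots,f_r^p$ have no higher Koszul homology on $S$.
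The same is true on $R/p$, which is an iterated extension of projective $S$-modules.

(1) Let $\mathfrak b\subset R\langle\xi\rangle$ be the divided power ideal generated by $p$ and the $\xi^{[\nu]}$ with $\nu\neq0$.
Let $\mathfrak r:=(\xi_1-f_1,\dots,\xi_r-f_r)$.
We claim that $\mathfrak r\cap\mathfrak b=\mathfrak r\mathfrak b$.
If $\sum_ib_i(\xi_i-f_i)\in\mathfrak b$, then $\sum_ib_if_i=0$ in $R\langle\xi\rangle/\mathfrak b=R/p$.
So $b_i\equiv\sum_je_{ij}f_j\pmod{\mathfrak b}$ for an alternating matrix $(e_{ij})$ over $R$.
Replacing $b_i$ by $b_i+\sum_je_{ij}(\xi_j-f_j)\in\mathfrak b$ does not change the sum, which proves the claim.

The ideal $\mathfrak r\mathfrak b$ is stable under divided powers.
Hence the divided powers on $\mathfrak b$ descend to its image in $R\langle\xi\rangle/\mathfrak r$.
This image contains $p$ and the $f_i$.
The universal property of the envelope now follows from that of $R\langle\xi\rangle$.

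(2) For an $R$-module $M$, the module $M\otimes\cD_V(U)$ is the zeroth Koszul homology of the sequence $(\xi_i-f_i)_i$ on $M\otimes R\langle\xi\rangle$.
For $M=S$, this Koszul complex computes
\[
S\otimes^L_{\F_p[\xi]}\F_p\langle\xi\rangle,
\]
where $\xi_i$ acts on $S$ by $f_i$.
The algebra $\F_p\langle\xi\rangle$ is free over $\F_p[\xi]/(\xi_1^p,\dots,\xi_r^p)$, with basis the $\xi^{[p\nu]}$.
So the higher Koszul homology vanishes, and
\begin{equation}\label{e basis}
S\otimes\cD_V(U)=\bigoplus_{\nu}\bigl(S/(y_1^q,\dots,y_r^q)\bigr)\,\xi^{[p\nu]}.
\end{equation}
The higher Koszul homology then also vanishes whenever $M$ is an iterated extension of projective $S$-modules.
Thus tensoring with $\cD_V$ preserves the exact sequences of the standard filtration.

(3) Let $\mathrm{Fil}_j$ be the sum of the terms of \eqref{e basis} with $|\nu|\leq j$.
We check how it behaves under a change of generators.
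If $y'_i\equiv\sum_lb_{il}y_l\pmod{JR}$, then $f'_i\equiv\sum_lb_{il}^{q/p}f_l\pmod{pR}$.
All positive divided powers of $p$ are divisible by $p$.
Hence, in $S\otimes\cD_V(U)$,
\[
\xi'^{\,[p\nu]}=\prod_i\Bigl(\sum_lb_{il}^{q/p}\xi_l\Bigr)^{[p\nu_i]}
=\sum_{(e_{il})}\ \prod_{i,l}b_{il}^{e_{il}q/p}\,\xi_l^{[e_{il}]},
\]
where the sum is over the matrices of non-negative integers with $\sum_le_{il}=p\nu_i$.
The element $\xi_l^{[e]}$ is an $S$-multiple of $\xi_l^{[p\lfloor e/p\rfloor]}$.
So a term in which some $e_{il}$ is not divisible by $p$ lies in $\mathrm{Fil}_{|\nu|-1}$.
For the remaining terms, we use
\[
\xi_l^{[pe]}\xi_l^{[pe']}=\tbinom{pe+pe'}{pe}\xi_l^{[p(e+e')]}=\tbinom{e+e'}{e}\xi_l^{[p(e+e')]}.
\]
It follows that $\mathrm{Fil}_j$ does not depend on the generators, and that the bases of $\mathrm{Fil}_j/\mathrm{Fil}_{j-1}$ are related by the matrix $\Gamma^j((b_{il}^q))$.
These are the transition matrices of $F_q^*(\Gamma^j(N_V^\vee))$.
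\end{proof}

\begin{prop}\label{p cohomology}
With Notation \ref{n envelope}, the following statements hold.
\begin{enumerate}
\item Assume that $N_V$ is ample, and fix an integer $b\geq1$.
There is a constant $C$ such that, for every $a\geq1$, all $q\gg0$, and $0\leq l\leq b$,
\[
\sum_{i<\dim V}\len H^i(Z_a,\cM\otimes\cD_V(lq))\leq C\lambda_aq^n.
\]
\item Assume that $N_V$ is nef.
There is an integer $d\geq1$ such that, for every $a\geq1$ and all $q\gg0$,
\[
H^i(Z_a,\cD_V(-lq))=0\qquad(i\neq\dim V,\ l\geq d).
\]
\end{enumerate}
The lower bound for $q$ may depend on $a$, but $C$ and $d$ do not.
\end{prop}

\begin{proof}
Cohomology on $Z_a$ commutes with filtered colimits.
By Lemma \ref{l envelope}, we have
\[
\len H^i(Z_a,\cM\otimes\cD_V(lq))\leq\sum_{\cG}\sum_{j\geq0}h^i(Z,\cH_{q,j}\otimes\cG(lq))
\]
for every $l\in\Z$, where $\cG$ runs through the graded pieces of the standard filtration.
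The right-hand side is zero for $i>\dim V$.
For $i<\dim V$, apply Proposition \ref{p Frobenius}.
For fixed $a$, there are finitely many bundles $\cG$, and their ranks add up to $\lambda_a$.
\end{proof}

\subsection{Sections detected by the envelopes}

The essential point of the next result is that $s$ depends on neither $a$ nor $q$.

\begin{prop}\label{p faithful}
With Notation \ref{n envelope}, fix an integer $b\geq1$ and set $s:=2(b\delta+1)$.
For every $a\geq1$ and all $q\gg0$, the kernel of
\[
\theta\colon H^0(Z_a,\cM(bq))\to H^0(Z_a,\cM\otimes\cD_V(bq))
\]
is killed by $p^s$.
Consequently, for fixed $a$ and $b$,
\[
\liminf_{q\to\infty}\frac{\len\im\theta}{q^n}\geq(\lambda_a-s\mu_a)\frac{\delta b^n}{n!}.
\]
\end{prop}

\begin{proof}
Choose a smooth closed point $x\in V$ and trivialise $\MO(1)$ near $x$.
We can write the completed local ring of $\P^{n+c}_W$ at $x$ as $W[[z_1,\dots,z_n,w_1,\dots,w_c]]$, in such a way that $J=(p,w_1,\dots,w_c)$ and $y_i=z_i$ for $1\leq i\leq r$.
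The completed stalk of $\cM$ is then $M[[z]]$, where $M$ is $W[[w]]/(p,w)^a$ or its Matlis dual.
The standard filtration is induced by a filtration of $M$.

For $\beta\in\Z_{\geq0}^n$, set
\[
e_\beta:=\prod_{i=1}^r\bigl\lfloor p\beta_i/q\bigr\rfloor!,
\qquad
\Lambda:=\prod_\beta W\cdot\frac{z^\beta}{e_\beta}\subset K[[z]].
\]
Since $e_\beta e_{\beta'}$ divides $e_{\beta+\beta'}$, the module $\Lambda$ is a subring of $K[[z]]$.
It contains $W[[z]]$ and all the elements $f^\nu/\nu!$.
By Lemma \ref{l envelope}(1), sending $\xi^{[\nu]}$ to $f^\nu/\nu!$ defines a map from the stalk of $\cM\otimes\cD_V$ at $x$ to
\[
M\otimes_W\Lambda=\prod_\beta M\cdot\frac{z^\beta}{e_\beta}.
\]
Let $u\in\ker\theta$, and let $\sum_\beta u_\beta z^\beta\in M[[z]]$ be its expansion at $x$.
Its image in $M\otimes_W\Lambda$ is zero, which means that $e_\beta u_\beta=0$ for all $\beta$.
If $|\beta|\leq(b\delta+1)q$, then the $p$-adic valuation of $e_\beta$ is at most
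\[
\frac{p|\beta|}{q(p-1)}\leq s.
\]
Hence the expansion of $p^su$ has no terms of degree at most $(b\delta+1)q$.

Suppose that $p^su\neq0$.
Its leading term for the standard filtration is a non-zero section of $\cG(bq)$, for some graded piece $\cG$.
This section vanishes at $x$ to order greater than $(b\delta+1)q$.
Choose an integer $b'$, depending on $a$, such that each graded piece embeds into a direct sum of copies of $\MO_Z(b')$.
We obtain a divisor in $|\MO_Z(bq+b')|$ whose multiplicity at $x$ is greater than $(b\delta+1)q$.
However, this multiplicity is at most the degree $(bq+b')\delta$ of the divisor.
For $q\geq b'\delta$ we reach a contradiction, so $p^su=0$.

A module killed by $p^s$ has length at most $s$ times the length of its submodule killed by $p$.
Thus
\[
\len\im\theta\geq\len H^0(\cM(bq))-s\,h^0(\cM[p](bq)).
\]
The sheaves $\cM$ and $\cM[p]$ have generic lengths $\lambda_a$ and $\mu_a$ along $Z$.
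The last assertion follows by taking the leading terms of their Hilbert polynomials.
\end{proof}

\section{Hartshorne's conjecture}

\subsection{The intersection theorem}

\begin{theorem}\label{t main}
Let $Z$ be a smooth projective variety over $k$.
Let $X$ and $Y$ be lci subvarieties of $Z$ such that $N_X$ is ample, $N_Y$ is nef, and $\dim X+\dim Y\geq\dim Z$.
Then $X\cap Y\neq\emptyset$.
\end{theorem}

\begin{proof}
Suppose that $X\cap Y=\emptyset$.
Then neither $X$ nor $Y$ is equal to $Z$.
Set $n:=\dim Z$ and $m:=n-\dim Y$, so that $1\leq m\leq\dim X$.

Embed $Z$ in $\P^{n+c}_k$ so that the coordinates $x_0,\dots,x_n$ have no common zero on $Z$, and adopt Notation \ref{n thickening} and Notation \ref{n envelope}.
Fix $d$ as in Proposition \ref{p cohomology}(2) for $V=Y$.
For $a\geq1$ and $q\geq pa$, consider the morphism
\[
\pi:=(x_0^{dq}:\dots:x_n^{dq})\colon Z_a\to P=\P^n_W.
\]
It is finite, because $\pi^*\MO_P(1)=\MO_{Z_a}(dq)$ is ample.
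The image of $\MO_{Z_a}\to\cD_Y$ is the structure sheaf of a closed subscheme $Y'\subset Z_a$ whose support is contained in $Y$.
Set
\[
A:=\pi_*\MO_{Z_a},\quad A':=\pi_*\MO_{Y'},\quad\cF:=\pi_*\cD_Y,\quad\cE:=\pi_*(\omega_{Z_a}\otimes\cD_X).
\]
Comparing relative dualising complexes over $W$, we find $\pi^!\MO_P(-n-1)[1]\simeq\omega_{Z_a}$.
Duality for $\pi$ therefore gives a functorial isomorphism
\begin{equation}\label{e finite duality}
\DD(\pi_*\cQ)\simeq\pi_*R\mathcal{H}om_{Z_a}(\cQ,\omega_{Z_a})
\end{equation}
for coherent sheaves $\cQ$ on $Z_a$.
In particular, $\DD A\simeq\pi_*\omega_{Z_a}$.
Let
\[
A\xrightarrow{\ \alpha\ }A'\xrightarrow{\ \beta\ }\cF,\qquad\DD A\xrightarrow{\ \gamma\ }\cE
\]
be the natural maps.

\setcounter{step}{0}

\begin{step}\label{s1 main}
There is a constant $C_1$, independent of $a$ and $q$, with the following property.
For every $a$ and all $q\gg0$, conditions (a)--(c) of Proposition \ref{p key} hold, and
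\[
\|\DD A\|+h\leq C_1\lambda_aq^n.
\]
\end{step}

\begin{proof}[Proof of Step \ref{s1 main}]
We have $H^i((\DD A)(l))=H^i(Z_a,\omega_{Z_a}(ldq))$.
So (a) holds for $q\gg0$ by Serre vanishing, and
\[
\lim_{q\to\infty}\frac{\|\DD A\|}{q^n}=\lambda_a\sum_{l=1}^{n+1}\frac{\delta(ld)^n}{n!}.
\]
Since $\dim Y=n-m$, condition (b) follows from Proposition \ref{p cohomology}(2) and the choice of $d$.
Since $m\leq\dim X$, condition (c) and the bound for $h$ follow from Proposition \ref{p cohomology}(1), with $V=X$ and $b=(n+1)d$.
\end{proof}

\begin{step}\label{s2 main}
Condition (d) of Proposition \ref{p key} holds.
\end{step}

\begin{proof}[Proof of Step \ref{s2 main}]
By \eqref{e finite duality}, the morphism $\gamma\circ\DD\alpha$ is the push-forward of a morphism
\[
R\mathcal{H}om_{Z_a}(\MO_{Y'},\omega_{Z_a})\to\omega_{Z_a}\otimes\cD_X
\]
in the derived category of $Z_a$.
The source vanishes outside $Y$, and the target vanishes outside $X$.
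As $X\cap Y=\emptyset$, the complex $R\mathcal{H}om$ between them is zero in a neighbourhood of every point.
Hence every morphism between them is zero.
\end{proof}

\begin{step}\label{s3 main}
There is a constant $C_2$ such that, for all integers $a\geq1$ and $t\geq n+1$,
\begin{equation}\label{e final}
\Bigl(1-\frac{4(td\delta+1)(c+1)}{a+c}\Bigr)\frac{\delta d^n}{n!}\,t\leq C_2.
\end{equation}
\end{step}

\begin{proof}[Proof of Step \ref{s3 main}]
Fix $a$ and $t$.
By Step \ref{s1 main}, Step \ref{s2 main}, and Proposition \ref{p key}, we have
\[
r_t(\gamma)+r_t(\beta\circ\alpha)\leq\len H^0(Z_a,\MO_{Z_a}(tdq))+C_2\lambda_aq^nt^{n-1}
\]
for $q\gg0$, where $C_2$ depends only on $C_1$ and $n$.
Divide by $q^n$ and let $q\to\infty$.
To the two terms on the left we apply Proposition \ref{p faithful}, with $b=td$ and with $(\cM,V)$ equal to $(\omega_{Z_a},X)$ and $(\MO_{Z_a},Y)$ respectively.
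For $s=2(td\delta+1)$, we obtain
\[
2(\lambda_a-s\mu_a)\frac{\delta(td)^n}{n!}\leq\lambda_a\frac{\delta(td)^n}{n!}+C_2\lambda_at^{n-1}.
\]
Dividing by $\lambda_at^{n-1}$ and using \eqref{e mu} gives \eqref{e final}.
\end{proof}

Letting $a\to\infty$ in \eqref{e final}, we get $\delta d^nt/n!\leq C_2$ for every $t\geq n+1$.
This fails for large $t$.
Therefore $X\cap Y\neq\emptyset$.
\end{proof}

\subsection{Applications}

\begin{theorem}\label{t all char}
Let $Z$ be a smooth projective variety over an algebraically closed field of arbitrary characteristic.
Let $X$ and $Y$ be smooth subvarieties with ample normal bundles such that $\dim X+\dim Y\geq\dim Z$.
Then $X\cap Y\neq\emptyset$.
\end{theorem}

\begin{proof}
By Theorem \ref{t main}, only characteristic zero remains.
Suppose that $X\cap Y=\emptyset$, and spread out $X,Y\subset Z$ over a finitely generated subring of the base field.
After localising this ring, we may assume that the three models are smooth and projective with geometrically integral fibres, that the models of $X$ and $Y$ are disjoint, and that their normal bundles are relatively ample.
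The geometric fibre over a closed point then contradicts Theorem \ref{t main}.
\end{proof}

\begin{theorem}\label{t pi1}
Let $Z$ be a smooth projective variety over $k$, and let $X\subset Z$ be a smooth subvariety with ample normal bundle such that $2\dim X\geq\dim Z$.
Then $\pi_1(X)\to\pi_1(Z)$ is surjective.
\end{theorem}

\begin{proof}
Let $Z'\to Z$ be a connected finite \'etale cover.
We have to show that the inverse image of $X$ is connected.
Each of its connected components is a smooth subvariety of $Z'$ of dimension $\dim X$.
Its normal bundle is a finite pullback of $N_X$, and hence is ample.
By Theorem \ref{t main}, any two components meet, so there is only one.
\end{proof}

We finish by showing that ordinary infinitesimal neighbourhoods do not have the finiteness property of Proposition \ref{p cohomology}(1).
The bundle below is a variant of Gieseker's example in \cite{Gie71}.

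\begin{ex}\label{e infinite}
Let $p$ be any prime, and consider a general $4\times2$ matrix of quadratic forms on $\P^2_k$.
Having rank at most one at a given point is a condition of codimension three.
So the matrix defines an exact sequence of vector bundles
\[
0\to\MO(-2)^{\oplus2}\to\MO^{\oplus4}\to\cQ\to0.
\]
A fibre of $\P(\cQ)\to\P^3$ is the zero set of the two quadratic forms in a linear combination of the rows.
Pairs of quadratic forms with a common factor have codimension four.
Hence $\P(\cQ)\to\P^3$ is finite, and $\cQ$ is ample.
It follows that $N:=(F_{q_0}^*\cQ)(-1)$ is ample for a large power $q_0$ of $p$.
For $b:=2q_0+1$ and any $q$, we have an exact sequence
\[
0\to F_q^*N^\vee\to\MO(q)^{\oplus4}\to\MO(bq)^{\oplus2}\to0.
\]
Comparing dimensions of global sections shows that $H^1(F_q^*N^\vee)\neq0$.
On any line, the quotient $\Sym^q(N^\vee)/F_q^*N^\vee$ splits into line bundles of negative degree, so it has no global sections.
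Thus $H^1(\Sym^q(N^\vee))\neq0$ for every $q$.

Let $Z$ be the projective completion of the total space of $N$, and let $X\simeq\P^2$ be the zero section.
Then $N_X\simeq N$ is ample and $\dim X=2$, whereas
\[
\varprojlim_jH^1(Z,\MO_Z/I_X^j)\simeq\prod_{j\geq0}H^1(X,\Sym^j(N^\vee))
\]
is infinite-dimensional.
\end{ex}

\end{document}
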